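# The Sample Cost of Inverting an Unknown Gaussian Covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** A map that turns Gaussian samples with unknown covariance $\Sigma$ into samples with covariance $\Sigma^{-1}$ transfers algorithms and hardness results between covariance models and precision models. The existing guarantee for such a map in dimension $d$ requires $n\gg d^3$ input samples. We determine the cost of this operation. Producing $k$ samples with vanishing total variation error is possible above the threshold $n_\star=d+(d^{1/3}+k^{1/3})^3$ and impossible below it, up to a factor $1+o(1)$. Thus, one output sample costs $2d$ inputs, and $d$ output samples cost $9d$. Above the threshold, the error is $O(\sqrt{\log n/n})$ for every positive definite $\Sigma$, and the map only requires a draw from an explicit log-concave density that does not depend on the data. Below the threshold, the error of every map tends to one when $k$ and $d$ have the same order.

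Keywords: average-case reduction; free probability; Le Cam deficiency; matrix Bessel function; Wishart distribution

## 1 Introduction

### 1.1 Setup

Gaussian models place structure either on the covariance matrix or on its inverse. Sparsity, bandedness and low-rank perturbations have been studied in both forms, usually by separate arguments. A procedure that inverts the covariance of a sample without knowing it would connect all such pairs of models at once. We find the number of observations that this procedure needs.

Let $X\in\mathbb R^{n\times d}$ have independent $\mathcal N(0,\Sigma)$ rows, and let $W=X^\top X$. An *inversion kernel* is a randomized map, not depending on $\Sigma$, from $X$ to a matrix $Y\in\mathbb R^{d\times k}$. The columns of $Y$ should be independent $\mathcal N(0,\Sigma^{-1})$ vectors. The smallest achievable error is the deficiency of Le Cam (1964),
$$
\delta(n,k,d)=\inf_{\text{kernels}}\ \sup_{\Sigma\succ0}\ \mathrm{TV}\{\mathrm{Law}_\Sigma(Y),\ \mathcal N(0,\Sigma^{-1})^{\otimes k}\}.\tag{1}
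$$
Learning $\mathcal N(0,\Sigma)$ in total variation takes order $d^2$ observations (Devroye et al., 2020). A kernel that works with $n$ of order $d$ must therefore succeed without learning the distribution.

### 1.2 Prior Literature on Transforming Gaussian Samples

The closest work is Brennan and Bresler (2020), who invert a covariance to obtain computational lower bounds for negatively spiked sparse principal component analysis. Their kernel multiplies $W^{-1/2}$ by a scaled, uniformly random orthonormal frame. They justify it by showing that a Wishart matrix and a rescaled inverse Wishart matrix are close in Kullback–Leibler divergence when $n\gg d^3$. This requirement limits the parameter range of their hardness theorem. They regard the limitation as an artefact of the method and leave its removal open (their Section 3.5).

Other transformations leave the unknown covariance uninverted. These include sample amplification (Axelrod et al., 2024), thinning of Wishart matrices (Dharamshi et al., 2025), and reductions to the spiked Wigner model (Bresler and Harbuzova, 2025). Lou et al. (2024) construct reductions between location models by finding an exact signed kernel and approximating it with a Markov kernel. We follow that general plan, but construct and analyze the approximation differently. We know of no earlier bound that makes (1) vanish for $n$ of order $d$, and of no matching lower bound.

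### 1.3 Prior Literature on Matrix Bessel Functions

The exact signed kernel for (1) comes from classical ingredients. Ghurye and Olkin (1969) give an unbiased estimator of a Gaussian density. Its Fourier transform is a Bessel function of matrix argument (Herz, 1955), which takes negative values.

Brézin and Gross (1980) found the leading large-dimensional behavior of the related unitary integral by solving its differential equations, and Zuber (2008) treats the orthogonal group. Novak (2022) proves an expansion of the oscillatory unitary integral for small arguments. The functional $\mathcal F$ in (4) is a real, rectangular and oscillatory form of the Brézin–Gross formula. We assume no asymptotic result about these integrals, and verify each required property of $\mathcal F$ directly.

### 1.4 Our Contributions

We show that (1) has a sharp transition at
$$
n_\star(d,k)=d+(d^{1/3}+k^{1/3})^3 .\tag{2}
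$$
There are three parts to this result. First, we construct a kernel whose error vanishes whenever $n\ge(1+\epsilon)n_\star$. This lowers the requirement from cubic to linear in $d$, without conditions on $\Sigma$. Second, we prove that no kernel succeeds when $n\le(1-\epsilon)n_\star$. The proof assumes neither equivariance nor bounded computation. Third, our kernel runs in polynomial time, so statistical and computational guarantees pass between covariance and precision models with a constant-factor change in sample size once $n\ge10d$.

## 2 A Log-Concave Inversion Kernel

### 2.1 Construction

Define
$$
N=n+k,\quad r=\min(d,k),\quad \ell=\max(d,k),\quad (\alpha,\beta,\gamma)=(r,\ \ell,\ n-d)/N,
$$
so that $\alpha+\beta+\gamma=1$. Our kernel is $Y=W^{-1/2}B$, where $B\in\mathbb R^{d\times k}$ is independent of $X$. The density of $B$ is proportional to a symmetric function $\psi(x)$ of the squared singular values $x=(x_1,\ldots,x_r)$ of $B/N$. We build $\psi$ in three steps.

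The first step identifies the spectrum that $B$ must have. Let
$$
\xi(w)=(w+\alpha)(w+\beta)(\gamma-w)/w .\tag{3}
$$
When $n>n_\star$, this function has three real critical points $w_-<0<w_+<w_c$, with critical values $0\le x_-<x_+<c_*<1$. For $y\in(x_-,x_+)$, the equation $\xi(w)=y$ has a pair of nonreal roots. Put $\rho(y)=|\mathrm{Im}\,w|/(\pi y)$ there, and $\rho=0$ elsewhere. Lemma A.3 proves these statements and shows that $\rho$ has mass $\alpha$. Define
$$
\nu_*=\rho(y)\,dy+(1-\alpha)\delta_0,\qquad \Delta=c_*-x_+,\qquad R_1=x_++\Delta/2,\qquad R_2=x_++3\Delta/4 .
$$
For $0<u<\alpha$, define $q(u)>0$ by $\int_0^{q(u)^2}\rho=u$. The reference configuration is $x_i^\circ=q\{(i-1/2)/N\}^2$ for $i=1,\ldots,r$.

The second step gives the leading term of $\log\psi$. Let $\nu_x=N^{-1}\sum_i\delta_{x_i}+(1-\alpha)\delta_0$. For a finitely supported probability measure $\nu$ on $[0,\infty)$, let $c=c(\nu)$ be the unique number above its support such that
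$$
\omega(dy)=\frac{\nu(dy)}{2s(y)},\qquad s(y)=\sqrt{c-y},
$$
is a probability measure. Define
$$
\mathcal F(\nu)=-\frac c2+\int s\,d\nu-\frac14\iint\log\{s(y)+s(y')\}\,\nu(dy)\nu(dy'),\qquad
G_\nu(t)=\int\frac{\omega(dy)}{s(y)+s(t)} .\tag{4}
$$
The same definitions apply to $\nu_*$ with $c=c_*$, and we write $G_*=G_{\nu_*}$.

The third step adds a correction and a cutoff. Take $\nu^\circ=\nu_{x^\circ}$, with atoms $y_0<\cdots<y_J$ and with its own $s$ and $\omega$. The function $t\mapsto\int\omega(dy)/(t-y)$ has one zero $b_j$ in each interval $(y_{j-1},y_j)$. Set
$$
H(t)=-\frac1{4s(t)^2}+\frac1{2s(t)}\Bigg\{\sum_{j=0}^J\frac1{s(y_j)+s(t)}-\sum_{j=1}^J\frac1{s(b_j)+s(t)}\Bigg\}.\tag{5}
$$
This function is smooth on $[0,R_2]$ for large $N$, by Lemma A.6. With $\zeta(t)=[1-\{(t-R_1)/(R_2-R_1)\}_+^3]_+^8$, we take
$$
\psi(x)=\exp\{N^2\mathcal F(\nu_x)\}\prod_{i=1}^r\zeta(x_i)\exp\Big(-\frac12\int_0^{x_i}H\Big),\tag{6}
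$$
which is understood to be zero when some $x_i\ge R_2$.

### 2.2 Sampling

The singular values of $B/N$, ordered as $0<z_1<\cdots<z_r<\sqrt{R_2}$, have density proportional to
$$
f(z)=\psi(z_1^2,\ldots,z_r^2)\prod_{i<j}(z_j^2-z_i^2)\prod_i z_i^{\ell-r}.\tag{7}
$$
Appendix C shows that $f$ is log-concave for large $N$. The first two steps of Algorithm 1 do not use the data.

> **Algorithm 1: Covariance inversion**
> 1. Draw $z$ from (7).
> 2. Independently draw uniform orthonormal frames $O_1\in\mathbb R^{d\times r}$ and $O_2\in\mathbb R^{k\times r}$, and set $B=N\,O_1\,\mathrm{diag}(z)\,O_2^\top$.
> 3. Return $Y=(X^\top X)^{-1/2}B$.

## 3 Theoretical Properties

We consider the two sides of (2), for a fixed $\epsilon\in(0,1)$.

(A1) The sample size satisfies $n\ge(1+\epsilon)\,n_\star(d,k)$.

(A2) The sample size satisfies $n\le(1-\epsilon)\,n_\star(d,k)$, along a sequence with $d+k\to\infty$.

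Neither condition restricts $\Sigma$ or the ratio $k/d$. The first theorem is uniform in these quantities.

**Theorem 3.1.** *There are constants $C$ and $n_0$, depending only on $\epsilon$, with the following property. If (A1) holds and $n\ge n_0$, then for every $\Sigma\succ0$ the output of Algorithm 1 satisfies*
$$
\mathrm{TV}\{\mathrm{Law}_\Sigma(Y),\ \mathcal N(0,\Sigma^{-1})^{\otimes k}\}\le C\sqrt{\log n/n}.
$$

The second theorem shows that $n_\star$ cannot be lowered.

**Theorem 3.2.** *If (A2) holds, then $\liminf\delta(n,k,d)>0$. If, in addition, $k/d$ is bounded away from zero and infinity, then $\delta(n,k,d)\to1$.*

The proofs are in the supplementary material. Both depend on the critical points of (3). Above the threshold, the gap between $x_+$ and $c_*$ keeps the spectrum of $B$ away from the singularity of (4). Below it, the positive critical points disappear. Any successful kernel would then force the positive semidefinite matrix $Y^\top WY$ to have limiting moments that no positive measure has.

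Because $n_\star\le9\max(d,k)$, composing a statistical procedure with Algorithm 1 gives the following consequence.

**Corollary 3.3.** *Let $n\ge10d$ and $k=\lfloor n/10\rfloor$, and consider any decision problem about a matrix $S\succ0$ with loss in $[0,1]$. Every procedure based on $k$ draws from $\mathcal N(0,S^{-1})$ yields a procedure based on $n$ draws from $\mathcal N(0,S)$ whose risk at each $S$ is larger by $O(\sqrt{\log n/n})$ at most. The additional computation is polynomial in $n$. The same holds with $S$ and $S^{-1}$ exchanged. If $d=o(n)$, then $k$ may be any fixed fraction of $n$ smaller than one.*

For a unit vector $v$, the corollary maps the spiked covariance $I+\theta vv^\top$ to $I-\theta(1+\theta)^{-1}vv^\top$ and preserves $v$. This is the inversion step of Brennan and Bresler (2020), with $n\gg d^3$ replaced by $n\ge10d$ at the cost of a constant factor in the number of samples.

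## 4 Discussion

The threshold (2) is asymptotic to $2d$ when $k\ll d$, equals $9d$ when $k=d$, and is asymptotic to $k$ when $k\gg d$. Three questions lie outside our results. First, we do not describe the window $n=\{1+o(1)\}n_\star$. In particular, the theorems do not establish the second-order term $3d^{1/3}k^{2/3}$ of (2) for $k\gg d$. Second, we do not claim that the rate in Theorem 3.1 is optimal. Third, the lower bound concerns unrestricted $\Sigma$, and structured classes may allow inversion with fewer than $2d$ observations.

---

# Supplementary Material

## A Theoretical Properties of the Kernel

Throughout this appendix, (A1) holds, $N$ is large, and all constants depend only on $\epsilon$. Note that $n\le N\le2n$ and $\gamma\ge1/2$. We write $\mathcal W_1$ for the Wasserstein distance of order one, and $x_{\max}=\max_ix_i$.

### A.1 Proof of Theorem 3.1

Where $\psi>0$, define $g_i=-(2/N)\,\partial_i\log\psi$ and the residuals
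$$
\mathcal E_i=1+x_ig_i^2-g_i-\frac1N\sum_{j\ne i}x_j\frac{g_i-g_j}{x_i-x_j}-\frac2Nx_i\,\partial_ig_i .\tag{8}
$$
Lemma A.1 bounds the Kullback–Leibler divergence of the output from the target by $CN\,\mathbb E\sum_i\mathcal E_i^2$. It remains to bound the residuals.

For a function $g$ of one variable, define
$$
\mathcal Q_\nu[g](t)=1+tg(t)^2-g(t)-\int y\,\frac{g(t)-g(y)}{t-y}\,\nu(dy),
$$
$$
\mathcal L_\nu[g](t)=\{2tG_\nu(t)-1\}g(t)-\int y\,\frac{g(t)-g(y)}{t-y}\,\nu(dy).
$$
Take $\nu=\nu_x$. Lemma A.4 gives $g_i=g(x_i)$ for $g=G_\nu+(H-2\zeta'/\zeta)/N$. It also gives $\partial_ig_i=g'(x_i)-K(x_i,x_i)/N$, where
$$
K(t,y)=\big[4s(t)s(y)\{s(t)+s(y)\}^2\big]^{-1}.
$$
Adding and subtracting the term $j=i$ in (8) yields
$$
\mathcal E_i=\mathcal Q_\nu[g](x_i)-\frac{x_i}{N}\,g'(x_i)+\frac{2x_i}{N^2}K(x_i,x_i).\tag{9}
$$

Let $t_N=A\sqrt{\log N/N}$, with $A$ as in Lemma A.2, and define
$$
\mathcal G=\{\mathcal W_1(\nu_x,\nu_*)\le t_N,\ x_{\max}\le R_1\}.
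$$
On $\mathcal G$, the cutoff equals one. Lemma A.5 gives $\mathcal Q_\nu[G_\nu]=0$, so $\mathcal Q_\nu[g]=\mathcal L_\nu[H]/N+tH^2/N^2$. By Lemma A.6, (9) becomes
$$
\mathcal E_i=N^{-1}\{\mathcal L_\nu[H](x_i)-x_iG_\nu'(x_i)\}+O(N^{-2}).
$$
The expression in braces vanishes when $\nu$ is replaced by $\nu^\circ$, by Lemma A.5. By Lemma A.6, this replacement changes it by $O(t_N)$. Hence $|\mathcal E_i|\le Ct_N/N$ on $\mathcal G$.

Outside $\mathcal G$ we use a crude bound. Since $\omega$ is a probability measure and each atom of $\nu$ has mass at least $1/N$, we have $s(x_{\max})\ge1/(2N)$. Therefore $G_\nu\le2N$, $G_\nu'\le4N^3$ and $K\le N^4$ on $[0,x_{\max}]$. On that interval, $(\zeta'/\zeta)^2$ and $|(\zeta'/\zeta)'|$ are at most $C\zeta(x_{\max})^{-1/4}$. Equation (9) gives $\mathcal E_i^2\le CN^6\zeta(x_{\max})^{-1/2}$.

Combining the two bounds with Lemma A.2, the divergence is at most
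$$
CN\cdot r\,\{t_N^2/N^2+N^6e^{-N/C}\}\le C\log N/N .
$$
Pinsker's inequality completes the proof. ∎

### A.2 Upper Bound for the Divergence

**Lemma A.1.** *For every $\Sigma\succ0$,*
$$
\mathrm{KL}\{\mathrm{Law}_\Sigma(Y)\,\|\,\mathcal N(0,\Sigma^{-1})^{\otimes k}\}\le CN\,\mathbb E\sum_i\mathcal E_i^2 .
$$

*Proof.* Let $W_0=\Sigma^{-1/2}W\Sigma^{-1/2}$. Then $\Sigma^{1/2}W^{-1/2}=W_0^{-1/2}O$ for an orthogonal matrix $O$ that depends on $W$. The law of $B$ is rotation invariant, so we may assume $\Sigma=I$.

For a matrix $Z$, let $x(Z)$ be the $r$ largest squared singular values of $Z/N$. Changing variables from $B$ to $Y$ produces the Jacobian $(\det W)^{k/2}$. This factor changes the Wishart law with $n$ degrees of freedom into the one with $N$ degrees of freedom. For every bounded test function $\phi$, it follows that
$$
\mathbb E\,\phi\{x(B),Y\}\ \propto\ \int\mathbb E\big[\phi\{x(\Gamma Y),Y\}\,\psi\{x(\Gamma Y)\}\big]\,dY,\tag{10}
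$$
where $\Gamma$ is an $N\times d$ standard Gaussian matrix.

Let $D=\mathrm{diag}(\sigma_1,\ldots,\sigma_r)$ contain the singular values of $Y$. Then $x(\Gamma Y)$ has the law of $x(\Gamma_0D)$, where $\Gamma_0$ is an $N\times r$ standard Gaussian matrix. Define $\Psi(Z)=\psi\{x(Z)\}$ on $\mathbb R^{N\times r}$. It has compact support. It is $C^2$ because a symmetric $C^2$ function of the eigenvalues of a symmetric matrix is a $C^2$ function of the matrix (Lewis and Sendov, 2001). The density of $Y$ is $\varphi(Y)\propto\mathbb E\Psi(\Gamma_0D)>0$.

Consider the $r\times r$ matrix $\mathcal M(Z)$ with entries $\sum_{a=1}^N\partial_{ai}\partial_{aj}\Psi(Z)$. Rotating $Z$ on the left leaves $\mathcal M$ unchanged, and rotating $Z$ on the right conjugates it. At a diagonal $Z$, sign symmetry shows that $\mathcal M$ is diagonal. Write $\psi_i=\partial\psi/\partial x_i$. Second-order perturbation of the eigenvalues of $Z^\top Z$ gives
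$$
N^2\partial_{ai}^2\Psi=\begin{cases}2\psi_i+4x_i\psi_{ii},&a=i,\\ 2(x_i\psi_i-x_a\psi_a)/(x_i-x_a),&a\le r,\ a\ne i,\\ 2\psi_i,&a>r.\end{cases}
$$
Summing over $a$ shows that $I+\mathcal M/\Psi$ has eigenvalues $\mathcal E_1,\ldots,\mathcal E_r$. Also, $\mathcal M=0$ wherever $\Psi=0$.

Gaussian integration by parts gives $\partial_{\sigma_i}\mathbb E\Psi(\Gamma_0D)=\sigma_i\,\mathbb E\mathcal M_{ii}(\Gamma_0D)$. Consequently,
$$
\partial_{\sigma_i}\log\varphi+\sigma_i=\sigma_i\,\frac{\mathbb E\{\Psi\,(I+\mathcal M/\Psi)_{ii}\}}{\mathbb E\Psi}.
$$
By (10), tilting by $\Psi$ produces the conditional law of $x(B)$ given $Y$. Jensen's inequality therefore yields
$$
\|\nabla\log\varphi(Y)+Y\|_F^2=\sum_i(\partial_{\sigma_i}\log\varphi+\sigma_i)^2\le\|Y\|^2\,\mathbb E\Big(\sum_i\mathcal E_i^2\ \Big|\ Y\Big).
$$
The Gaussian logarithmic Sobolev inequality (Gross, 1975) bounds the divergence by half the expectation of the left side.

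Finally, $\|Y\|^2\le N^2\|W^{-1}\|$, and $W$ is independent of $B$. Proposition 10.4 of Halko et al. (2011) states that, for $n-d\ge4$ and $t\ge1$,
$$
\mathbb P\Big\{\|W^{-1}\|^{1/2}\ge \frac{e\sqrt n}{n-d+1}\,t\Big\}\le t^{-(n-d+1)}.
$$
Since $n-d\ge N/2$, this gives $\mathbb E\|W^{-1}\|\le C/N$, and the lemma follows. ∎

### A.3 Concentration of the Singular Values

The next proof adapts the energy method of Ben Arous and Guionnet (1997), using convexity along monotone rearrangements (McCann, 1997). Its last step follows the treatment of the largest eigenvalue in Ben Arous et al. (2001).

**Lemma A.2.** *For a sufficiently large constant $A$, we have $\mathbb E\{\zeta(x_{\max})^{-1/2}1_{\mathcal G^c}\}\le e^{-N/C}$.*

*Proof.* Divide $(0,\alpha)$ into $r$ consecutive intervals of length $1/N$. For an ordered vector $z$, let $T(u)=z_i$ on the $i$th interval, and put $h=T-q$. Let $\mathcal O$ be the set of pairs $(u,v)$ lying in different intervals, and define
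$$
I_N=\mathcal F(\nu_*)+\frac12\iint_{\mathcal O}\log|q(u)^2-q(v)^2|\,du\,dv+(\beta-\alpha)\int_0^\alpha\log q .
$$

*Step 1: upper bound for the density.* The function $x\mapsto\mathcal F(\nu_x)$ is concave by Lemma A.4. Use its tangent plane at $x^\circ$, Lemma A.6, the identity $T^2-q^2=2qh+h^2$, and the bound $G_*\ge1/(2\sqrt{c_*})\ge1/2$. These give
$$
\mathcal F(\nu_x)\le\mathcal F(\nu_*)-\int qG_*(q^2)h-\frac14\|h\|_2^2+\frac CN .\tag{11}
$$
Concavity of the logarithm gives $\log T\le\log q+h/q$. On $\mathcal O$, it also gives
$$
\log|T(u)^2-T(v)^2|\le\log|q(u)^2-q(v)^2|+\frac{h(u)-h(v)}{q(u)-q(v)}+\frac{h(u)+h(v)}{q(u)+q(v)} .\tag{12}
$$
Both fractions are at least $-1$ everywhere. Extending their integrals from $\mathcal O$ to the whole square therefore costs at most $2r/N^2$.

The fractions are absolutely integrable, because $T$ is a step function and $|q(u)-q(v)|\ge|u-v|$ by Lemma A.3. Remove the strip $|q(u)-q(v)|<\varepsilon$, symmetrize, and let $\varepsilon\downarrow0$. The truncated Hilbert transforms of a bounded, compactly supported density converge in $L^2$. Hence half the integral of the two fractions equals
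$$
\int_0^\alpha 2h(u)q(u)\ \mathrm{p.v.}\!\!\int\frac{\rho(y)\,dy}{q(u)^2-y}\,du .
$$
The terms linear in $h$ from (11), (12) and $(\beta-\alpha)\log T$ now sum to $\int hq\,\mathcal D(q^2)$, with $\mathcal D$ as in Lemma A.3. This integral is zero by that lemma. Since $H$ is bounded,
$$
f(z)\le\exp\big(N^2I_N-N^2\|h\|_2^2/4+CN\big)\prod_i\zeta(x_i).\tag{13}
$$

*Step 2: lower bound for the normalizing constant.* Take independent $z_i=q(U_i)$, where $U_i$ is uniform on the $i$th interval. Each $z_i$ has density at most $N$. For these configurations, $\zeta(x_i)=1$ and $\mathcal W_1(\nu_x,\nu_*)\le1/N$. Jensen's inequality and Lemma A.6 give
$$
\log\int f\ge\mathbb E\log f(z)-r\log N\ge N^2I_N-CN\log N .
$$
The domain of $f$ has volume at most one, and $\mathcal W_1(\nu_x,\nu_*)\le2\|h\|_2$. For large $A$, (13) therefore implies
$$
\mathbb E\big[\zeta(x_{\max})^{-1/2}\,1\{\mathcal W_1(\nu_x,\nu_*)>t_N\}\big]\le e^{-N}.\tag{14}
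$$

*Step 3: the largest value.* Label the $x_i$ exchangeably and condition on $x_2,\ldots,x_r$. By (14), it suffices to consider configurations for which $\nu_{(0,x_2,\ldots,x_r)}$ is within $t_N+1/N$ of $\nu_*$. The conditional density of $x_1$ at $t$ is proportional to $\zeta(t)e^{\Phi(t)}$, where
$$
\Phi(t)=N^2\{\mathcal F(\nu_{(t,x_2,\ldots,x_r)})-\mathcal F(\nu_{(0,x_2,\ldots,x_r)})\}+\sum_{j\ge2}\log|t-x_j|+\frac{\ell-r-1}{2}\log t-\frac12\int_0^tH .
$$
Define
$$
V(t)=\int\log|t-y|\,\rho(y)\,dy+\frac{\beta-\alpha}2\log t-\frac12\int_0^tG_* .
$$
By Lemmas A.4 and A.6, the first term of $\Phi$ is $-(N/2)\int_0^tG_*+O(Nt_N)$.

For $t\in[R_1,R_2]$, bound $\log|t-y|$ above by $\log\max(|t-y|,\Delta/8)$. This function is Lipschitz in $y$, and it equals $\log|t-y|$ on the support of $\nu_*$. Thus $\Phi(t)\le NV(t)+o(N)$ uniformly on $[R_1,R_2]$.

Next let $J_0=[x_++\Delta/8,\ x_++\Delta/4]$. The average of $\log|t-y|$ over $t\in J_0$ is uniformly Hölder continuous in $y$. The average of $\Phi$ on $J_0$ is therefore $N$ times the average of $V$, up to $o(N)$.

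Lemma A.3 gives $V'(t)=\mathcal D(t)/2\le-(t-x_+)/2$ on $(x_+,c_*)$. It follows that $\sup_{[R_1,R_2]}V\le\inf_{J_0}V-\Delta^2/32$. Applying Jensen's inequality to the conditional normalizing constant on $J_0$, we obtain
$$
\mathbb E\big\{\zeta(x_1)^{-1/2}1(x_1>R_1)\mid x_2,\ldots,x_r\big\}\le\exp\{-N\Delta^2/32+o(N)\}.
$$
Sum over the $r$ labels, use $\Delta\ge1/C$, and add (14). ∎

### A.4 Auxiliary Results

**Lemma A.3.** *The critical points and critical values of $\xi$ are as stated in Section 2.1, and $\Delta\ge1/C$. The density $\rho$ has mass $\alpha$, the density $2z\rho(z^2)$ is at most one, and $\int\nu_*(dy)/(2\sqrt{c_*-y})=1$. The function*
$$
\mathcal D(t)=2\,\mathrm{p.v.}\!\!\int\frac{\rho(y)\,dy}{t-y}+\frac{\beta-\alpha}{t}-G_*(t)
$$
*vanishes on $(x_-,x_+)$ and is at most $-(t-x_+)$ on $(x_+,c_*)$. For large $t$, the root of $\xi(w)=t$ that tends to zero is $\int y\rho(y)\,dy/(t-y)$.*

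*Proof.* Put $\tau=\gamma-\alpha-\beta$ and $p=\alpha\beta\gamma$. Then
$$
\xi(w)=-w^2+\tau w+\gamma(\alpha+\beta)-\alpha\beta+p/w,\qquad \xi'(w)=\tau-2w-p/w^2 .
$$
On $(0,\infty)$, the concave function $\xi'$ has its maximum at $p^{1/3}$. With $(a_1,a_2,a_3)=(\alpha^{1/3},\beta^{1/3},\gamma^{1/3})$, this maximum is
$$
\eta=\tau-3p^{1/3}=(a_3-a_1-a_2)(a_1^2+a_2^2+a_3^2+a_1a_3+a_2a_3-a_1a_2).\tag{15}
$$
The second factor is at least $a_3^2$. Hence $\eta$ has the sign of $n-n_\star$, and (A1) gives $\eta\ge1/C$. There are thus two positive critical points $w_+<p^{1/3}<w_c$. Since $\xi'\ge\eta/2$ on $[p^{1/3},p^{1/3}+\eta/4]$, we have $\Delta\ge\eta^2/8$. The expansion of $\xi$ also gives $c_*\le1/4+1/4+1/9<1$.

On $(-\infty,0)$, the function $\xi$ is strictly concave and tends to $-\infty$ at both ends. Its maximizer $w_-$ lies in $[-\beta,-\alpha]$, and $x_-\ge0$, with equality only if $\alpha=\beta$. The equation $\xi(w)=x_+$ already has three positive roots, counted with multiplicity. It has no negative root, so $x_-<x_+$.

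All critical values are real. The three roots of $\xi(w)=t$ are therefore analytic in the upper half-plane and continuous on its closure. Label them so that $w_1<w_2<w_3$ for $t\in(x_+,c_*)$. Following them along the real line gives these facts:

- $w_1\in(0,w_+)$ for $t>x_+$, and $w_3>w_c$ for $t<c_*$.
- $w_2=\bar w_3$ for $t>c_*$, and $w_2=\bar w_1$ for $x_-<t<x_+$.
- At infinity, $w_1\sim p/t$, $w_2\sim-\sqrt{-t}$ and $w_3\sim\sqrt{-t}$.
- For $t<x_-$, we have $w_2<w_-<w_1<0$. At $t=0$, $(w_1,w_2,w_3)=(-\alpha,-\beta,\gamma)$.

The root $w_1$ is never real in the open upper half-plane, so its imaginary part is negative there. Cauchy's formula gives
$$
w_1(t)=\int\frac{y\rho(y)\,dy}{t-y}.
$$
Letting $t\uparrow0$ shows that $\rho$ has mass $\alpha$. Evaluating the cubic at $w=-\alpha$ gives $\prod_j(w_j+\alpha)=\alpha t$. On $(x_-,x_+)$, this implies $|\mathrm{Im}\,w_1|^2\le|w_1+\alpha|^2\le t$. Hence $2z\rho(z^2)\le2/\pi$.

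Let $s(t)=\sqrt{c_*-t}$. The function $(w_3-w_2)/(2s)$ is analytic in the upper half-plane, continuous on its closure, and tends to one at infinity. Its imaginary part on the real line is $-\pi t\rho(t)/\{2s(t)\}$. Therefore,
$$
\frac{w_3-w_2}{2s(t)}=1+\int\frac{y\rho(y)\,dy}{2s(y)(t-y)} .\tag{16}
$$
At $t=0$, this is the asserted normalization of $\nu_*/(2s)$.

We have $1/\{s(y)+s(t)\}=\{s(y)-s(t)\}/(t-y)$. Together with (16) and $w_1+w_2+w_3=\tau$, this gives
$$
tG_*(t)=\tfrac12(1+w_1)-\tfrac12(w_3-w_2)=\gamma-w_3 .
$$
It follows that $t\mathcal D(t)=2\,\mathrm{Re}\,w_1-w_1-w_2$, which vanishes on $(x_-,x_+)$. On $(x_+,c_*)$, it equals $w_1-w_2$. There $w_2-w_1\ge w_2-w_+\ge t-x_+$, because $\xi'\le1$ on $(0,\infty)$. Since $t<1$, the last inequality for $\mathcal D$ follows. ∎

**Lemma A.4.** *For $\nu=\nu_x$,*
$$
\partial_i\mathcal F(\nu_x)=-\frac{G_\nu(x_i)}{2N},\qquad G_\nu'(t)=\int K(t,y)\,\nu(dy),\qquad \partial_iG_\nu(t)=-\frac{K(t,x_i)}N .
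$$
*The function $x\mapsto\mathcal F(\nu_x)$ is concave on $[0,\infty)^r$.*

*Proof.* Write $s_i=s(x_i)$ and $s=s(t)$. If $c$ is treated as a free variable, then
$$
\partial_c\mathcal F=-\frac12\Big\{1-\int\frac{\nu(dy)}{2s(y)}\Big\}^2,
$$
which vanishes at $c(\nu)$. Differentiating at fixed $c$ gives
$$
\partial_i\mathcal F=-\frac1{2Ns_i}\Big[1-\int\frac{\nu(dy)}{2\{s_i+s(y)\}}\Big]=-\frac{G_\nu(x_i)}{2N}.
$$
The formula for $G_\nu'$ is immediate from (4).

Let $m_3=\int s(y)^{-3}\nu(dy)$. Implicit differentiation gives $\partial_ic=1/(Ns_i^3m_3)$, and direct differentiation gives $\partial_cG_\nu(t)=-m_3/(4s)$. Hence
$$
N\partial_iG_\nu(t)=\frac{2s_i+s}{4s_i^3(s_i+s)^2}-\frac1{4s\,s_i^3}=-K(t,x_i).
$$
Pad $x$ and a direction $v$ with zeros to length $N$. The Hessian of $\mathcal F$ in direction $v$ is then $-(2N^2)^{-1}\sum_{i<j}K(x_i,x_j)(v_i-v_j)^2\le0$. ∎

**Lemma A.5.** *Every finitely supported $\nu$ satisfies $\mathcal Q_\nu[G_\nu]=0$. For $\nu=\nu^\circ$, we also have $\mathcal L_\nu[H](t)=tG_\nu'(t)$.*

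*Proof.* Define the rational functions $v(t)=\int\nu(dy)/(t-y)$ and $\mathcal R(t)=\int\omega(dy)/(t-y)$. Then $G_\nu=v/2-s\mathcal R$. Substitution gives
$$
\mathcal Q_\nu[G_\nu](t)=1+t\{(c-t)\mathcal R^2-v^2/4\}+\int\frac{yG_\nu(y)}{t-y}\,\nu(dy).
$$
The right side is rational and tends to zero at infinity. Its only possible poles are the atoms of $\nu$. The left side is analytic off $[c,\infty)$, so there are no poles, and the function is zero.

For $\nu=\nu^\circ$, we have $\mathcal R=\prod_{j=1}^J(t-b_j)/\prod_{j=0}^J(t-y_j)$. Equation (5) can thus be written as
$$
2H=\frac{(s\mathcal R)'}{s\mathcal R}+\frac{\Lambda}{s},\qquad \Lambda(t)=\sum_{j=0}^J\frac{s(y_j)}{t-y_j}-\sum_{j=1}^J\frac{s(b_j)}{t-b_j}.
$$
Since $\mathcal L_\nu[H]=-2ts\mathcal RH+\int yH(y)\nu(dy)/(t-y)$, we obtain
$$
\mathcal L_\nu[H]-tG_\nu'=-t\mathcal R\Lambda-\frac t2v'+\int\frac{yH(y)}{t-y}\,\nu(dy).
$$
Again, the right side is rational, vanishes at infinity, and can have poles only below $c$, where the left side is analytic. It is therefore zero. ∎

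**Lemma A.6.** *Let $\nu$ be finitely supported in $[0,R_2]$, with $\mathcal W_1(\nu,\nu_*)=\varepsilon\le1/C$. Then*
$$
|c(\nu)-c_*|+|\mathcal F(\nu)-\mathcal F(\nu_*)|+\|G_\nu-G_*\|_{C^2[0,R_2]}\le C\varepsilon .
$$
*Moreover, $\mathcal W_1(\nu^\circ,\nu_*)\le1/N$ and $\|H\|_{C^2[0,R_2]}\le C$.*

*Proof.* For $|c-c_*|\le\Delta/8$ and $y\in[0,R_2]$, the function $\sqrt{c-y}$ is bounded above and below by positive constants. All integrands in the definitions of $c$, $\mathcal F$ and $G$ consequently have bounded derivatives of every fixed order. The $c$-derivative of $\int\nu(dy)/(2\sqrt{c-y})$ is negative and bounded away from zero. These facts prove the first claim.

The second claim holds because $q^2$ is monotone with values in $[0,1]$. For the third, interlacing implies that every smooth $\phi$ satisfies
$$
\Big|\sum_{j=0}^J\phi(y_j)-\sum_{j=1}^J\phi(b_j)\Big|\le|\phi(y_0)|+\int_0^{x_+}|\phi'|.
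$$
Apply this inequality to the summands in (5) and to their first two derivatives in $t$. ∎

## B Lower Bounds for Arbitrary Kernels

We place a proper prior on $\Sigma$ and compare two laws of $(\Sigma,Y)$. Under the *ideal law*, $Y$ has the target distribution given $\Sigma$. Under the *kernel law*, it is generated from $X$. Their total variation distance is at most the error of the kernel.

Unless stated otherwise, $\Sigma^{-1}$ is standard Wishart with $2d$ degrees of freedom. Put $M=I+W$. By conjugacy, under the kernel law,
$$
\Omega=M^{1/2}\Sigma^{-1}M^{1/2}\ \text{ is standard Wishart with $n+2d$ degrees of freedom, independent of }(X,Y).\tag{17}
$$

### B.1 Proof of Theorem 3.2

Passing to subsequences, assume $k/d\to\kappa\in[0,\infty]$. We may increase $n$, because $\delta$ is nonincreasing in $n$.

*Case 1: $0<\kappa<\infty$.* Let $\lambda_\star=1+(1+\kappa^{1/3})^3$. We may assume $n/d\to\lambda\in(1,\lambda_\star)$. Suppose that some kernels have errors bounded away from one along a subsequence.

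Lemma B.1 then provides positive semidefinite matrices of bounded norm whose moments converge to numbers $\mu_j(\lambda)$. There is consequently a finite, compactly supported measure $\pi_\lambda$ on $[0,\infty)$ with
$$
w(t):=\int\frac{y\,\pi_\lambda(dy)}{t-y}=\sum_{j\ge1}\mu_j(\lambda)t^{-j}\qquad\text{for large }t .
$$
We claim that this series solves
$$
\tilde\xi\{w(t)\}=t,\qquad \tilde\xi(w)=(w+1)(w+\kappa)(\lambda-1-w)/w,\tag{18}
$$
and has leading coefficient $\kappa(\lambda-1)$.

To see this, temporarily take $\lambda>\lambda_\star$ and apply Lemma B.1 to Algorithm 1. Its error vanishes by Theorem 3.1, and its output satisfies $Y^\top WY=B^\top B$. Lemmas A.2 and A.3, rescaled by $N/d$, show that $\mu_j(\lambda)$ is the $j$th coefficient of the small root of (18). By Lagrange inversion, that coefficient is a polynomial in $\lambda$. The function $\mu_j$ is rational, so the two agree for all $\lambda>1$. This proves the claim.

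Return to $1<\lambda<\lambda_\star$. The factorization (15) shows that $\tilde\xi'<0$ on $(0,\infty)$. Since $\mu_1>0$, the largest point $t_0$ of the support of $\pi_\lambda$ is positive. On $(t_0,\infty)$, the function $w$ is positive, decreasing and analytic, and it satisfies (18). In particular, $w<\lambda-1$ there.

Thus $w$ has a finite positive limit as $t\downarrow t_0$, at which $\tilde\xi'\ne0$. The inverse function theorem extends $w$ analytically across $t_0$, with real values on the real line. By Stieltjes inversion, $y\,\pi_\lambda(dy)$ has no mass near $t_0$. This contradiction proves that $\delta\to1$.

The remaining cases use a common observation. Suppose that a statistic of $(\Sigma,Y)$ is asymptotically normal with variance $2/a$ under the ideal law. Suppose that, under every kernel law, it equals $V-\log\chi^2_b$ with $V$ independent of $\chi^2_b$, where $b\to\infty$ and $\limsup b/a<1$. Take the interval of half-width $\sqrt{2/a}$ around the ideal center. For a standard normal $Z$, its ideal probability tends to $\mathbb P(|Z|\le1)$. Its kernel probability is at most $\mathbb P(|Z|\le\sqrt{b/a})+o(1)$. Hence $\liminf\delta>0$.

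*Case 2: $\kappa=0$.* Here $\limsup n/d<2$. For the first column $y$ of $Y$, use the statistic
$$
\log(y^\top\Sigma y)-\tfrac23\log\|y\|^2 .
$$
Under the ideal law, it equals $\tfrac13\log\chi^2_d-\tfrac23\log\chi^2_{2d}$ with independent terms, so $a=3d$. Under a kernel law, (17) gives $y^\top\Sigma y=y^\top My/\chi^2_{n+d+1}$, with the denominator independent of $(X,Y)$. Thus $b=n+d+1$, and the observation applies. The event $y=0$ is counted as falling outside the interval.

*Case 3: $\kappa=\infty$.* We may assume $n\to\infty$ and $\limsup n/k<1$. Use the prior $\Sigma=\sigma^2I$ with $\sigma^{-2}\sim\chi_1^2$, and the statistic $\log(\sigma^2\|Y\|_F^2)$. Its ideal law is that of $\log\chi^2_{kd}$. Under a kernel law, $(1+\|X\|_F^2)/\sigma^2$ is $\chi^2_{nd+1}$ and is independent of $(X,Y)$. The observation applies with $a=kd$ and $b=nd+1$. ∎

### B.2 Moments Forced by a Successful Kernel

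**Lemma B.1.** *Fix $\kappa\in(0,\infty)$. There are rational functions $\mu_j$, without poles on $[0,\infty)$, with the following property. Suppose that $k/d\to\kappa$, $n/d\to\lambda<\infty$, and a sequence of kernels has errors bounded away from one. Along a subsequence, there are realizations $(X,Y)$ for which $Y^\top WY/d^2$ has bounded norm and*
$$
d^{-1}\mathrm{tr}\,(Y^\top WY/d^2)^j\to\mu_j(\lambda),\qquad j\ge1 .
$$
*If the errors tend to zero, the realizations can be chosen in any prescribed events whose probabilities tend to one.*

*Proof.* Write $\overline{\mathrm{tr}}=d^{-1}\mathrm{tr}$, and define
$$
U=Y^\top\Sigma Y/d,\qquad P=Y^\top Y/d^2,\qquad S=Y^\top MY/d^2 .
$$
Under the ideal law, $U=Z^\top Z/d$ and $P=Z^\top\Gamma^\top\Gamma Z/d^2$ in joint distribution. Here $Z$ and $\Gamma$ are independent standard Gaussian matrices of sizes $d\times k$ and $2d\times d$. The norms of $U$ and $P$ are bounded with probability tending to one. The normalized trace of each word in $(U,P)$ converges in probability to a constant that depends only on $\kappa$.

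A diagonal argument gives events $\mathcal A_d$, with ideal probability tending to one, on which the norm bounds and all these convergences hold. Under the kernel law, $\mathbb P(\mathcal A_d)$ is bounded away from zero. Choose realizations $(X,Y)$ for which the conditional probability of $\mathcal A_d$ is also bounded away from zero. If the errors vanish, this choice can be made inside the prescribed events.

Let $\tilde Y=M^{1/2}Y/d$ and $\Theta=d\,\Omega^{-1}$. Then $S=\tilde Y^\top\tilde Y$ and $U=\tilde Y^\top\Theta\tilde Y$. The conditional event $\mathcal A_d$ intersects $\{\|\Omega\|\le Cd\}$ for large $d$. Hence the deterministic matrices $S$ and $P$ have bounded norms. Pass to a subsequence along which all their joint moments converge.

Define $D_j=\tilde YP^j\tilde Y^\top$ for $j\ge0$. Cyclicity of the trace gives
$$
\overline{\mathrm{tr}}(UP^{j_1}\cdots UP^{j_h})=\overline{\mathrm{tr}}(\Theta D_{j_1}\cdots\Theta D_{j_h}),\qquad
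\overline{\mathrm{tr}}(D_{j_1}\cdots D_{j_h})=\overline{\mathrm{tr}}(SP^{j_1}\cdots SP^{j_h}).
$$

We use asymptotic freeness in the following form (Voiculescu, 1991; Collins and Śniady, 2006). An orthogonally invariant symmetric matrix with bounded norm and a limiting spectral law is asymptotically free, in probability, from bounded deterministic matrices with convergent joint moments. By (17), this applies to $\Theta$ and the $D_j$.

The limiting law of $\Theta$ is an inverse Marchenko–Pastur law. Its mean is $1/(\lambda+1)$, and its moments are rational in $\lambda$ with a pole only at $-1$. The mixed moment formula for free variables (Nica and Speicher, 2006, Theorem 14.4) sums, over noncrossing partitions, the free cumulants of $\Theta$ times the moments of the $D_j$ indexed by the Kreweras complement. Separating the partition into singletons gives
$$
\lim\overline{\mathrm{tr}}(UP^{j_1}\cdots UP^{j_h})=(\lambda+1)^{-h}\lim\overline{\mathrm{tr}}(SP^{j_1}\cdots SP^{j_h})+\text{lower terms}.
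$$
The lower terms are products of limiting traces with fewer than $h$ copies of $S$ in each trace. Their coefficients are rational in $\lambda$, with a pole only at $-1$.

The left side must equal its ideal value, because $\mathcal A_d$ has conditional probability bounded away from zero. The same is true of the moments of $P$ alone. Induction on $h$ now determines every joint moment of $(S,P)$ as a rational function of $\lambda$ that does not depend on the kernel. Since $Y^\top WY/d^2=S-P$, the lemma follows. ∎

## C Computation

We show that (7) is log-concave under (A1) for large $N$. On its support, $c(\nu_x)\le R_2+1/4\le5/4$, so $G_{\nu_x}\ge1/3$ on $[0,x_{\max}]$. By Lemma A.4, the Hessian of $N^2\mathcal F$ in the variables $z_i=\sqrt{x_i}$ is at most $-(N/3)I$. The terms containing $H$ contribute $O(1)$ to this Hessian, by Lemma A.6. The function $\log\zeta$ is concave and nonincreasing, so $\log\zeta(z_i^2)$ is concave. The remaining terms $\log(z_j-z_i)$, $\log(z_j+z_i)$ and $\log z_i$ are concave on the ordered domain.

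Evaluating $f$ requires one monotone scalar equation for $c$ and elementary functions, since an antiderivative of $H$ is
$$
\tfrac12\log s+\sum_{j=1}^J\log\{s(b_j)+s\}-\sum_{j=0}^J\log\{s(y_j)+s\}.
$$
The support of $f$ lies in the unit cube. By Lemma A.3, it contains the cube of side $1/(2N)$ centered at $(\sqrt{x_i^\circ})_{i\le r}$. On this smaller cube, $\log f$ is within $CN^2\log N$ of its maximum. A log-concave density with an evaluation oracle and such bounds can be sampled to total variation error $1/N$ in polynomial time (Lovász and Vempala, 2006). Algorithm 1 therefore runs in polynomial time in the real-arithmetic model, and the sampling error does not affect the rate in Theorem 3.1.
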